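\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\df}{def}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\R}{\mathbb R}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\e}{\varepsilon}

\title{Logarithmic stability in Gel'fand's inverse interior spectral problem under a lower curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider two closed Riemannian manifolds of diameter at most $D$ whose sectional curvatures and volumes of unit balls are bounded from below. Suppose that their eigenvalues below $\ln\frac1\delta$, and the corresponding eigenfunctions on a small ball, agree up to an error $\delta$. We prove that the Gromov--Hausdorff distance between the manifolds is at most $Ce^{CD}(\ln\frac1\delta)^{-c}$. No upper curvature bound and no injectivity radius bound is assumed. Earlier general estimates were at best of $\log\log$ type and required two-sided curvature bounds. Examples of Sol manifolds show that the form of the new estimate is optimal. The proof uses neither unique continuation nor the Boundary Control method. It rests on a monotonicity formula for an operator-valued distance function.
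\end{abstract}

\section{Introduction}

\subsection{Interior spectral data and the class of manifolds}

Let $(M,g,p)$ be a closed connected Riemannian manifold with a base point, and let $H=-\Delta_g$. Its \emph{interior spectral data} consist of a ball $B(p,r_0)$ with its metric, the eigenvalues of $H$, and the restrictions of the orthonormal eigenfunctions to the ball. These data determine $(M,g)$ \cite{KrKL}. The stability problem asks how close two manifolds must be when finitely many of their data nearly agree.

Bosi, Kurylev and Lassas \cite{BKL} obtained a $\log\log$ estimate. They assumed bounds on the diameter, the injectivity radius, and the Ricci tensor with three derivatives, and left open whether the second logarithm is needed. We show that it is not, and that lower bounds on curvature and volume are enough.

\begin{definition}
For $n\ge2$, $v>0$ and $D\ge1$, let $\mathbf M(n,v,D)$ be the class of smooth closed connected pointed Riemannian $n$-manifolds with
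\[
\operatorname{Sec}\ge-1,\qquad \vol B(x,1)\ge v\ \text{ for all }x,\qquad \operatorname{diam}\le D .
\]
\end{definition}

Limits of such manifolds are Alexandrov spaces, whose singular points may be dense.

\begin{definition}\label{def:close}
Let $0<r_0\le1$, $B_i=B(p_i,r_0)\subset M_i$, $L\ge1$ and $0<\delta\le1/e$. The data of $M_1$ and $M_2$ are \emph{$(L,\delta)$-close} if the following hold.
\begin{itemize}
\item[(i)] There is a diffeomorphism $\Psi:B_1\to B_2$ with $\Psi(p_1)=p_2$ and $(1+\delta)^{-1}g_1\le\Psi^*g_2\le(1+\delta)g_1$.
\item[(ii)] The eigenvalues of $H_1$ and $H_2$ below $L$ are covered by finitely many disjoint intervals $I_q$ of length at most $\delta$, each meeting $[0,L)$.
\item[(iii)] If $E^i_q$ is the spectral subspace of $H_i$ for $I_q$, there is a unitary map $W_q:E_q^1\to E^2_q$ with $\|(W_qf)\circ\Psi-f\|_{L^2(B_1)}\le\delta\|f\|$.
\end{itemize}
\end{definition}

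The condition becomes weaker when $L$ decreases or $\delta$ increases. Data that are $\delta$-close in the sense of \cite{BKL} are $(1/\delta,\delta)$-close.

\subsection{Main results}

\begin{theorem}\label{main}
There are $c=c(n)>0$ and $C=C(n,v,r_0)$ with the following property. If the data of $M_1,M_2\in\mathbf M(n,v,D)$ are $(L,\delta)$-close, then
\begin{equation}\label{est}
d_{GH}\big((M_1,p_1),(M_2,p_2)\big)\le Ce^{CD}\Big(L^{-c}+\big(\ln\tfrac1\delta\big)^{-c}\Big).
\end{equation}
\end{theorem}

After rescaling, the class of \cite{BKL} is contained in some $\mathbf M(n,v,D)$. Hence the double logarithm there can be replaced by a single one, using only the eigenvalues below $\ln\frac1\delta$. By Perelman's stability theorem \cite{Kap}, $M_1$ and $M_2$ are homeomorphic when $L^{-1}$ and $\delta$ are small in terms of $n,v,r_0,D$.

\begin{theorem}\label{sharp}
Let $n\ge3$. There are $c,i_0>0$ such that for every large $D$ there are two isospectral, non-homeomorphic $n$-manifolds with $|\operatorname{Sec}|\le1$, injectivity radius at least $i_0$ and diameter at most $D$, whose data are $(L,e^{-L})$-close with $L=e^{cD}$, and whose Gromov--Hausdorff distance is at least $c$.
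\end{theorem}

Thus $e^{CD}$ in \eqref{est} cannot be replaced by a subexponential function of $D$. If that factor is kept, the second one cannot be replaced by a function that decays faster than all powers of $L$ and $\ln\frac1\delta$. So the double logarithm does have a place in the problem. For $L=\ln\frac1\delta$, the largest diameter for which the data control the manifold is of order $\ln\ln\frac1\delta$.

We do not determine the best exponent $c$, and Theorem \ref{sharp} says nothing about the range $L=1/\delta$. Collapsing manifolds, and manifolds with only a lower Ricci bound, are not covered.

\medskip\noindent\textbf{Constants and norms.} The constants $C,c$ depend only on $n,v,r_0$ and may change from line to line. Exponents of small or large parameters depend only on $n$. We write $A\lesssim B$ or $A=O(B)$ if $|A|\le Ce^{CD}B$. For example, $\vol M\lesssim1$. We denote $L^p$ norms by $\|\cdot\|_p$, the $L^2$ norm and the operator norm by $\|\cdot\|$, and the Hilbert--Schmidt and trace norms by $\|\cdot\|_{\HS}$ and $\|\cdot\|_{\tr}$.

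\subsection{Earlier work and plan of the paper}

Uniqueness in Gel'fand's problem for metrics was obtained by combining the Boundary Control method \cite{BK} with Tataru's unique continuation theorem \cite{Ta}. Stability without a rate was proved in \cite{AKKLT}. Double logarithmic rates are due to \cite{BKL}, to \cite{BILL} for manifolds with boundary, and to \cite{Lu} for Schr\"odinger operators. Collapse with bounded curvature is studied in \cite{KLLY,LLY}. Honda and Lu \cite{HL} proved stability without a rate under a two-sided Ricci bound and a lower volume bound. They ask whether a lower Ricci bound suffices. Exponential instability of related problems goes back to Mandache \cite{Ma}.

These stability results pass through unique continuation for waves, which is applied to metrics that are at least Lipschitz. The second logarithm comes from the growth of its cost near the light cone, see \cite{BKL,FO}. Limits of manifolds in $\mathbf M(n,v,D)$ need not have a Lipschitz metric on any open set, and we proceed differently.

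The data give a unitary map $W$ between spaces of low frequency functions that almost intertwines the Laplacians. Let $d_1,d_2$ be the distances to corresponding points of the two balls. We form an operator $R$, a smoothed maximum of $d_1$ and $W^*d_2W$. It dominates $d_1$, it is $1$-Lipschitz in an operator sense, and it agrees with $d_1$ near the base point. We prove that these properties force $R=d_1$, up to a polynomially small error in normalized trace. To this end we measure the excess of $e^{\tau R}$ over $e^{\tau d_1}$ by a trace $m(\tau)=O(\tau^{n+1})$, and show that $\tau^{-n-2}m(\tau)$ is almost nondecreasing. Curvature enters this step through the upper bound on the Hessian of $d_1$. Since only traces are estimated, errors that are small in $L^1$ are harmless.

Several ingredients have known relatives. The operator $R$ resembles the eikonal operators of \cite{BD}. Conjugating the heat semigroup by exponentials is Davies' method \cite{Da}, and its combination with the three lines theorem appears in \cite{CS}. The commutator in Section \ref{sec:comm} is the one behind Carleman estimates. Lemma \ref{smooth} uses heat flow commutators in the spirit of \cite{AT}, and the $L^1$ bound for $\Delta|\nabla a|^2$ from \cite{Sa}. The separation of variables on Sol manifolds is taken from \cite{BDV}.

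Section 2 contains the geometric estimates. Section 3 constructs $R$, and Section 4 proves the monotonicity formula. Section 5 constructs states that travel along geodesics. The theorems are proved in Section 6.

\section{Geometric preliminaries}

In this section $M\in\mathbf M(n,v,D)$.

\subsection{Heat kernel and Bochner formula}

Let $P_s=e^{-sH}$, with kernel $p_s$. We use the following standard consequences of the Ricci and volume bounds \cite{LY,Da,BGL}. Let $0<s\le1$, and let $\mathcal L$ be one of $1,\nabla_x,\nabla_y,\Delta,\nabla_x\nabla_y,\nabla\Delta$, of order $j$. Then
\begin{equation}\label{gauss}
|\mathcal Lp_s(x,y)|\le Cs^{-(n+j)/2}e^{-d(x,y)^2/Cs},\qquad |\nabla P_sf|\le e^{(n-1)s}P_s|\nabla f|,
\end{equation}
and $p_s(x,y)\ge cs^{-n/2}$ if $d(x,y)^2\le s$. In particular $H$ has $O(\lambda^{n/2})$ eigenvalues below $\lambda\ge1$. The operators $\nabla P_s$ and $P_s\dv$ have norm at most $Cs^{-1/2}$ on every $L^p$. Integration in $s$ gives
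\begin{equation}\label{approx}
\|f-P_sf\|_p\le Cs^{1/2}\|\nabla f\|_p,\qquad \|\nabla(f-P_sf)\|_1\le Cs^{1/2}\|\Delta f\|_1 .
\end{equation}
For Lipschitz $\chi$, Bochner's formula gives
\begin{equation}\label{boch}
\int\chi^2\Big(|\nabla^2f|^2+(\Ric+(n-1)g)(\nabla f,\nabla f)\Big)\le C\int\chi^2|\Delta f|^2+(\chi^2+|\nabla\chi|^2)|\nabla f|^2 .
\end{equation}
The tensor $\Ric+(n-1)g$ is nonnegative. Hence $\Gamma_2(a,f)=\langle\nabla^2a,\nabla^2f\rangle+\Ric(\nabla a,\nabla f)$ satisfies
\begin{equation}\label{g2}
\|\Gamma_2(a,f)\|_1\le C(\|\Delta a\|+\|\nabla a\|)(\|\Delta f\|+\|\nabla f\|).
\end{equation}
Put $X_a=\nabla a\cdot\nabla$ and $\D_a=2X_a+\Delta a$. The operator $\D_a$ is skew, and
\begin{align}
[\Delta,X_a]f&=2\Gamma_2(a,f)+\nabla\Delta a\cdot\nabla f=2\dv(\nabla^2a\,\nabla f)-\nabla\Delta a\cdot\nabla f,\label{cX}\\
\langle[H,\D_a]f,f\rangle&=4\int\nabla^2a(\nabla f,\nabla\bar f)+\int\nabla\Delta a\cdot\nabla|f|^2 .\label{cD}
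\end{align}
Call $a$ \emph{$Q$-regular} if $|\nabla a|+|\Delta a|+|\nabla\Delta a|\le Q$. For two such functions, \eqref{boch}--\eqref{cX} show that $G=\nabla a\cdot\nabla a'$ satisfies
\begin{equation}\label{G}
\|G\|_\infty+\|\nabla G\|_2+\|\Delta G\|_1\lesssim Q^2 .
\end{equation}

\subsection{Frames of gradients}

We use two results on non-collapsed manifolds with a lower Ricci bound. Call $x$ \emph{$(\e,r)$-good} if $B(x,4r)$ is $\e r$-close to a Euclidean ball in the Gromov--Hausdorff sense.
\begin{itemize}
\item[(A)] For fixed $\e>0$ and small $r$, the points that are not $(\e,r)$-good are covered by $C_\e\vol(M)\,r^{3/2-n}$ balls of radius $r$. This is the volume bound of Cheeger and Naber \cite{CN} for the effective stratum of dimension $n-2$. It is combined with volume convergence and the absence of singularities of codimension one \cite{CC}.
\item[(B)] Let $\theta>0$, and let $\e$ and $r$ be small in terms of $n$ and $\theta$. If $x$ is $(\e,r)$-good, there is a harmonic map $\beta:B(x,r)\to\R^n$ with
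$\frac12r^{-\theta}d(y,y')^{1+\theta}\le|\beta(y)-\beta(y')|\le2d(y,y')$ \cite[Theorem 7.10]{CJN}.
\end{itemize}
The number $\theta=\theta(n)\le1/100$ will be fixed in the proof of Lemma \ref{smooth}.

\begin{lemma}\label{frame}
Let $\ell>0$ be small and $r=\ell^\theta$. There are $Cr^{-3}$-regular functions $a_1,\dots,a_m$, with $m\lesssim r^{-n}$ and $|\nabla a_i|\le C$, such that
\[
\sum_i\nabla a_i\otimes\nabla a_i\ge cr^2g\quad\text{outside }\Omega\cup\Omega'.
\]
Here $\Omega$ is a union of $O(r^{3/2-n})$ balls of radius $r$, and $\vol\Omega'\lesssim\ell^{3/2}$.
\end{lemma}

\begin{proof}
Take $\Omega$ from (A). Cover the good points by $O(r^{-n})$ balls $B(x,r/8)$ with good centres. Fix one of them, let $\beta$ be as in (B), and let $y\in B(x,r/8)$.

By invariance of domain, $\beta(B(y,\ell))$ contains the ball of radius $\ell r/2$ about $\beta(y)$. Hence $\sup_{B(y,\ell)}|\nabla(\xi\cdot\beta)|\ge r/2$ for every unit vector $\xi$. By the mean value inequality for gradients of harmonic functions, the average of the matrix $(\nabla\beta_i\cdot\nabla\beta_j)$ over $B(y,2\ell)$ is at least $2cr^2$. Now apply the Poincar\'e inequality on these balls and then \eqref{boch}. The subset of $B(x,r/8)$ where the matrix has an eigenvalue below $cr^2$ has measure at most
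\[
Cr^{-4}\ell^2\int_{B(x,r/2)}|\nabla^2\beta|^2\le C\ell^2r^{n-6}.
\]
The union $\Omega'$ of these subsets has measure $O(\ell^2r^{-6})$, which is $O(\ell^{3/2})$.

Let $\chi$ be a Lipschitz cut-off equal to $1$ on $B(x,r/2)$ and supported in $B(x,3r/4)$. Let the $a_i$ be the components of the maps $a=P_{r^3}(\chi\,(\beta-\beta(x)))$. They have the stated bounds by \eqref{gauss}. Since $\chi\,(\beta-\beta(x))$ is harmonic in $B(x,r/2)$, \eqref{gauss} also gives $|\nabla a-\nabla\beta|\le Ce^{-c/r}$ on $B(x,r/8)$.
\end{proof}

Let $\mathbf a:\R^m\to T_xM$ send the $i$th basis vector to $\nabla a_i$, and put $\G=\mathbf a^T\mathbf a$.

\subsection{Smoothing of semiconcave functions}

The next lemma says that the heat flow preserves an upper Hessian bound, up to an error that is small in $L^1$.

\begin{lemma}\label{smooth}
Let $u$ and $\kappa$ be Lipschitz, with $|\nabla u|+|\kappa|+|\nabla\kappa|\le1$ and $\nabla^2u\le\kappa g$ in the barrier sense. Then $\rho=P_{h^2}u$ satisfies $\|(\nabla^2\rho-\kappa g)_+\|_1\lesssim h^{c_1}$ for small $h$, where $c_1=c_1(n)\in(0,1)$.
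\end{lemma}

\begin{proof}
By \cite{GW} we may assume that $u$ is smooth. Since $g-\nabla^2u\ge0$, integration against $1$ and against a cut-off gives
\[
\|\nabla^2u\|_1\lesssim1,\qquad \int_{B(x,r)}|\Delta u|\le Cr^{n-1}\quad(r\le1).
\]
As $\|\Delta P_tu\|_\infty\le Ct^{-1/2}$, we have $\|\Delta P_tu\|_2\lesssim t^{-1/4}$. Put $s=h^2$ and use Lemma \ref{frame} with $\ell=h$. In this proof $Q$ denotes bounds of the form $O(r^{-C})$ with $C$ independent of $\theta$.

\emph{Step 1: derivatives along the frame.} Let $a=a_i\pm a_j$ and $X=X_a$. We use
\[
XP_sf-P_sXf=-\int_0^sP_{s-t}[\Delta,X]P_tf\,dt .
\]
For $f=u$, the first formula in \eqref{cX} and \eqref{g2} give $\|[\Delta,X]P_tu\|_1\le Qt^{-1/4}$. Hence
\[
\|\nabla(XP_su-P_sXu)\|_1\le Q\int_0^s(s-t)^{-1/2}t^{-1/4}dt\le Qh^{1/2}.
\]
For $f=Xu$ we have $|f|\le C$ and $\|\nabla f\|_1\le Q$. Therefore
$\|\nabla P_tf\|_2^2\le\|\nabla P_tf\|_\infty\|\nabla P_tf\|_1\le Qt^{-1/2}$.
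The second formula in \eqref{cX} now gives $\|XP_sf-P_sXf\|_1\le Qh^{1/2}$. Together,
\[
\|X^2\rho-P_sX^2u\|_1\le Qh^{1/2}.
\]

Next, $\nabla^2f(\nabla a,\nabla a)=X^2f-\frac12\nabla G\cdot\nabla f$ with $G=|\nabla a|^2$. Let $G'=P_{s'}G$ with $s'=h^{2/3}$. By \eqref{approx} and \eqref{G}, $\|\nabla(G-G')\|_1\le Qh^{1/3}$. Also $|\nabla G'|+\|\nabla^2G'\|_2\lesssim1/s'$. By \eqref{approx}, both $\nabla G'\cdot\nabla\rho$ and $P_s(\nabla G'\cdot\nabla u)$ are therefore within $O(h/s')$ of $\nabla G'\cdot\nabla u$ in $L^1$. By polarization,
\[
\big\|\mathbf a^T\nabla^2\rho\,\mathbf a-P_s(\mathbf a^T\nabla^2u\,\mathbf a)\big\|_1\le Qh^{1/3}.
\]

\emph{Step 2: where the frame spans.} As matrices, $P_s(\mathbf a^T\nabla^2u\,\mathbf a)\le P_s(\kappa\G)$, and $\|P_s(\kappa\G)-\kappa\G\|_1\le Qh$. Outside $\Omega\cup\Omega'$, every unit vector is of the form $\mathbf a\xi$ with $|\xi|\le C/r$. So the integral of $|(\nabla^2\rho-\kappa g)_+|$ over this region is at most $Qh^{1/3}$. We fix $\theta$ so small that this is $O(h^{1/4})$.

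\emph{Step 3: the exceptional sets.} Since $\|\nabla^2\rho\|_2\lesssim h^{-1/2}$, the set $\Omega'$ contributes $O(h^{1/4})$. For a ball $B=B(x,r)$ write
\[
\nabla^2\rho=\nabla^2P_{r^2}u-\int_{h^2}^{r^2}\nabla^2P_t\Delta u\,dt .
\]
By \eqref{boch}, $\int_B|\nabla^2P_{r^2}u|\le Cr^{n-1}$. Applying \eqref{boch} and \eqref{gauss} on balls of radius $\sqrt t\le r$ gives
\[
\int_B|\nabla^2p_t(\cdot,y)|\le Ct^{-1}e^{-d(x,y)^2/Cr^2}.
\]
With the local bound for $\Delta u$, this yields $\int_B|\nabla^2\rho|\le Cr^{n-1}\ln\frac1h$. Thus $\Omega$ contributes $O(r^{1/2}\ln\frac1h)$.
\end{proof}

Call a tensor \emph{$Q$-elementary} if it is a sum of at most $Q$ terms $f\,\nabla a\otimes\nabla a'$, where $a,a'$ are $Q$-regular and $\|f\|_\infty+\|\nabla f\|_2\le Q$.

\begin{lemma}\label{elem}
If $\rho$ is $Ch^{-2}$-regular and $0<\e\le h$, then $\nabla^2\rho$ is within $O(\e)$ in $L^1$ of an $O(\e^{-C})$-elementary tensor.
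\end{lemma}

\begin{proof}
Use Lemma \ref{frame} with $r=\e^4$. Let $\psi(\lambda)=1/\max(\lambda,cr^2)$ and $J=\mathbf a\,\psi(\G)\mathbf a^T$. Then $0\le J\le I$, and $J=I$ outside a set of measure $O(\e^6)$. Since $\|\nabla^2\rho\|_2\lesssim\e^{-2}$, the tensor $\nabla^2\rho$ is within $O(\e)$ in $L^1$ of
\[
J\,\nabla^2\rho\,J=\mathbf a\,\psi(\G)\,(\mathbf a^T\nabla^2\rho\,\mathbf a)\,\psi(\G)\,\mathbf a^T .
\]
The entries of $\psi(\G)$ are $O(\e^{-C})$ in $L^\infty\cap W^{1,2}$. Moreover,
\[
2\nabla^2\rho(\nabla a_i,\nabla a_j)=X_{a_i}(\nabla\rho\cdot\nabla a_j)+X_{a_j}(\nabla\rho\cdot\nabla a_i)-X_\rho(\nabla a_i\cdot\nabla a_j).
\]
Replace each of the three inner products $G$ by $P_sG$, where $s$ is a large power of $\e$. By \eqref{approx} and \eqref{G}, the tensor changes by $O(\e)$ in $L^1$. The result is elementary by \eqref{gauss} and \eqref{boch}.
\end{proof}

\subsection{Distance coordinates}

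\begin{lemma}\label{coord}
If $|d(z,x)-d(z,y)|\le\e$ for all $z\in B(p,r_0/5)$, then $d(x,y)\lesssim\e^{1/2}$.
\end{lemma}

\begin{proof}
We may assume $\e\le1$. Let $a=r_0/6$ and $l=d(p,x)$. If $l\le a$, take $z=x$. Otherwise let $\zeta:[0,l]\to M$ be a shortest geodesic from $p$ to $x$, and put $f(s)=\cosh d(y,\zeta(s))$. By Toponogov's theorem $f''\le f$, so
\[
f(l)\sinh a\le f(a)\sinh l-f(0)\sinh(l-a).
\]
For the function $\cosh(l-s)$ this is an equality. That function differs from $f$ by $O(\e)$ at $s=0$ and $s=a$. Hence $f(l)\le1+O(\e)$.
\end{proof}

\section{An operator-valued distance function}

Let $M_1,M_2$ be as in Theorem \ref{main}. Define
\[
k=\min\big(L^{1/18},(\ln\tfrac1\delta)^{1/9}\big),\qquad \mu=k^3 .
\]
Our aim is the bound $d_{GH}\lesssim k^{-c}$, so we may assume that $k\ge Ce^{CD}$ with $C$ large. After weakening the hypothesis, we may also assume $L=\mu^6$ and $\delta=e^{-\mu^3}$.

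Let $\E_i=\bigoplus_qE^i_q$, let $\Pi_i$ be the orthogonal projection onto $\E_i$, and let $W=\bigoplus_qW_q$. Then $\|WH_1-H_2W\|\le\delta$ on $\E_1$. Since $\dim\E_1\lesssim\mu^{3n}$, we have $\|(Wf)\circ\Psi-f\|_{L^2(B_1)}\le\delta^{1/2}\|f\|$ on $\E_1$. As $W$ is unitary, it follows that for measurable $U\subset B_1$
\begin{equation}\label{local}
\|Wf\|^2_{L^2(M_2\setminus\Psi U)}\le\|f\|^2_{L^2(M_1\setminus U)}+C\delta^{1/2}\|f\|^2,\qquad f\in\E_1 .
\end{equation}

Fix $z\in B(p_1,r_0/4)$, and put $d_1=d(z,\cdot)$ and $d_2=d(\Psi z,\cdot)$. On $\E_1$ define
\[
R=\frac1{2\mu}\ln\Big(\Pi_1e^{2\mu d_1}\Pi_1+W^*\Pi_2e^{2\mu d_2}W\Big),\qquad 0\le R\le D+1 .
\]
In the rest of this section and in Section 4 we drop the index $1$. Everything proved there holds equally on $M_2$, for $d_2$ and $WRW^*$.

\begin{lemma}\label{R}
The operator $R$ has the following properties.
\begin{itemize}
\item[(a)] For $0\le\tau\le\mu$, $\ e^{2\tau R}\ge\Pi e^{2\tau d}\Pi$ and $e^{-2\tau R}\le\Pi e^{-2\tau d}\Pi$.
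\item[(b)] For $1\le\tau\le\mu/4$, $\ \operatorname{Re}\,(e^{\tau R}He^{-\tau R})\ge(1-C\tau/\mu)H-(1+C\tau/\mu)\tau^2$.
\item[(c)] Let $y\in B(z,r_0/4)$ and $1/k\le\gamma\le r_0/20$. If $f_0$ is supported in $B(y,\gamma)$ and $0\le\tau\le\mu$, then
$\|e^{\tau R}\Pi P_{\mu^{-4}}f_0\|\le Ce^{\tau(d(y)+3\gamma)}\|f_0\|$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $e^{2\mu R}\ge\Pi e^{2\mu d}\Pi$. The function $x^{\tau/\mu}$ is operator increasing and operator concave, and $x^{-\tau/\mu}$ is operator decreasing and operator convex \cite[Ch.~V]{Bh}. Both claims follow.

(b) Let $q(\lambda)=|\operatorname{Im}\sqrt\lambda|$. This function is subharmonic on $\mathbb C$ and satisfies $|q(\lambda)-q(\lambda')|\le|\lambda-\lambda'|^{1/2}$. The set $\{q\le a\}$ is the convex region
$\operatorname{Re}\lambda\ge(\operatorname{Im}\lambda)^2/4a^2-a^2$.
On either manifold, if $u=e^{\mu d_i}\phi$, then
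\[
\langle H_i\phi,e^{2\mu d_i}\phi\rangle=\|\nabla u\|^2-\mu^2\|u\|^2+2i\mu\operatorname{Im}\int\bar u\,\nabla d_i\cdot\nabla u .
\]
This number lies in $\|u\|^2\{q\le\mu\}$. Add the two contributions and use convexity. Allowing for the error $\delta e^{2\mu D}$ from the intertwining, we find that the numerical range of $e^{\mu R}He^{-\mu R}$ lies in $\{q\le\mu+1\}$.

For a unit vector $f\in\E$, consider the entire function $\nu(\zeta)=\langle e^{\zeta R}He^{-\zeta R}f,f\rangle$. It is bounded on vertical strips, and $\nu(-\bar\zeta)=\overline{\nu(\zeta)}$. We have $q(\nu)=0$ on $\operatorname{Re}\zeta=0$ and $q(\nu)\le\mu+1$ on $\operatorname{Re}\zeta=\mu$. The maximum principle gives
\begin{equation}\label{three}
\operatorname{Re}\nu(\zeta)\ge-q(\nu(\zeta))^2\ge-(1+1/\mu)^2(\operatorname{Re}\zeta)^2,\qquad|\operatorname{Re}\zeta|\le\mu .
\end{equation}
By Carath\'eodory's inequality on the disc $|\zeta|<\mu$, the Taylor coefficients of $\nu$ satisfy $|\nu_j|\le C(\nu_0+\mu^2)\mu^{-j}$. Here $\nu_0=\langle Hf,f\rangle$. Since $\operatorname{Re}\nu$ is even on the real axis,
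\[
|\operatorname{Re}\nu(x)-\nu_0-\nu_2x^2|\le C(\nu_0+\mu^2)(x/\mu)^4,\qquad 0\le x\le\mu/2 .
\]
Take $x=\sqrt{\tau\mu}$ and use \eqref{three}. This gives $\nu_2\ge-1-C\tau/\mu-C\nu_0/(\tau\mu)$. Now take $x=\tau$.

(c) Let $f=\Pi P_{\mu^{-4}}f_0$. By \eqref{gauss} and $\|(1-\Pi)P_{\mu^{-4}}\|\le e^{-\mu^2}$, the norm of $f$ outside $B(y,2\gamma)$ is at most $Ce^{-\mu^2}\|f_0\|$. By \eqref{local}, the same holds for $Wf$ outside $\Psi B(y,2\gamma)$. On that set $d_2\le d(y)+3\gamma$. This proves (c) for $\tau=\mu$. The general case follows from $\|e^{\tau R}f\|\le\|e^{\mu R}f\|^{\tau/\mu}\|f\|^{1-\tau/\mu}$.
\end{proof}

\section{The monotonicity formula}

Fix the constants
\[
b=n+1,\qquad\kappa_0=1+4/r_0,\qquad\Lambda=4b\kappa_0 ,
\]
and define the \emph{defect}
\[
\df(\tau)=\tr_{\E}\Big[P_{2b/\tau^2}\big(\Pi e^{-2\Lambda d}\Pi-e^{-2\Lambda R}\big)\Big].
\]
By Lemma \ref{R}(a), it is nonnegative and nondecreasing in $\tau$. This section proves the following estimate.

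\begin{proposition}\label{prop}
$\df(k)\lesssim k^{n-c}$.
\end{proposition}

\subsection{The weight and the monotone quantity}

Let $h=k^{-c_0}$ and $\gamma=h^{c_1/3}$. We choose $c_0=c_0(n)$ so small that the finitely many quantities $h^{-C}/k$ met below are at most $h$.

Put $u=(d^2+\gamma^2)^{1/2}$. Hessian comparison gives $\nabla^2u\le\kappa g$ with $\kappa=1+1/u$. The measure $\Delta u$ has mass $O(1)$, and $\|1-|\nabla u|^2\|_1\lesssim\gamma$. Set
\[
\rho=P_{h^2}u-2\gamma,\qquad w=e^{-2\Lambda\rho}.
\]
Apply Lemma \ref{smooth} to $\gamma^2u/4$, and use \eqref{gauss}--\eqref{boch}. We see that $\rho$ is $Ch^{-2}$-regular and
\begin{equation}\label{rho}
\begin{gathered}
d-3\gamma\le\rho\le d,\qquad|\nabla\rho|\le2,\qquad\|\Delta\rho\|_\infty+\|\nabla^2\rho\|_2\lesssim h^{-1},\\
\|1-|\nabla\rho|^2\|_1+\|(\nabla^2\rho-\kappa g)_+\|_1\lesssim\gamma .
\end{gathered}
\end{equation}

For $k\le\tau\le k^2$ let $\E^\tau=e^{\tau\rho}\E\subset L^2(M)$. There is a unique self-adjoint operator $Z_\tau$ on $\E^\tau$ such that
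\[
\|e^{Z_\tau}e^{\tau\rho}f\|=\|e^{\tau R}f\|,\qquad f\in\E .
\]
Extend it by zero to $L^2(M)$. By Lemma \ref{R}(a) and $\rho\le d$, we have $0\le Z_\tau\le(D+2)\tau$. Finally put
\[
T_\tau=e^{(\tau-\Lambda)\rho}P_{b/\tau^2}e^{-\tau\rho},\qquad m(\tau)=\tr(Z_\tau T_\tau^*T_\tau).
\]
By \eqref{gauss}, $0\le m(\tau)\lesssim\tau^{n+1}$.

The operator $\Theta_\tau=e^{\tau\rho}\Pi P_{\mu^{-4}}e^{-\tau\rho}$ is uniformly bounded and maps into $\E^\tau$. Removing $\Pi$ changes it by at most $e^{(D+2)\tau-\mu^2}$. Removing the exponentials then changes it by at most $C\tau\mu^{-2}$, by \eqref{gauss}. Hence
\begin{equation}\label{theta}
\|f-\Theta_\tau f\|\le C\mu^{-2}(\|\nabla f\|+\tau\|f\|).
\end{equation}

\subsection{The conjugated heat semigroup}

Let $k\le\sigma$ and $\tau=\sigma+\Lambda\le k^2$. Put $t=b/\sigma^2$ and $t'=b/\tau^2$, and define
\[
S_s=e^{\sigma\rho}P_se^{-\sigma\rho}=e^{-sA},\qquad A=H-\sigma^2|\nabla\rho|^2+\sigma\D_\rho,\qquad S=S_t .
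\]
Then
\begin{equation}\label{TT}
T_\tau=S_{t'}w^{1/2},\qquad T_\sigma^*T_\sigma=S^*wS .
\end{equation}

A \emph{chain} of length $\lambda\le4$ is a product of boundedly many factors $S_s$, $S_s^*$, $P_s$ whose times add up to $\lambda t$. Write $\partial f=(f,\sigma^{-1}\nabla f)$. The kernel of a chain $U$ satisfies
\begin{equation}\label{chain}
|U|+\lambda^{1/2}|\partial_xU|+\lambda^{1/2}|\partial_yU|\le C(\lambda t)^{-n/2}e^{-d(x,y)^2/C\lambda t}.
\end{equation}
For one factor this follows from \eqref{gauss}, because $s\sigma^2\le C$. For a product, use $|\nabla S_sf|\le CS_s(|\nabla f|+\sigma|f|)$ to move the gradient to the longest factor.

Let $\K=\partial^*\mathbf k\,\partial$, where $\mathbf k$ is a matrix-valued coefficient. Suppose that the chains $U,U'$ have lengths $\lambda\le\lambda'$, in either order. Then
\begin{align}
\|U\K U'\|_{\tr}&\lesssim\sigma^n\lambda^{-(n+2)/2}\|\mathbf k\|_1,\label{K1}\\
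\|U\K U'\|_{\tr}+\sigma^{n/2}\|U\K U'\|_{\HS}&\lesssim\sigma^n\lambda^{-1/2}(\lambda')^{-n-1}\|\mathbf k\|_2 .\label{K2}
\end{align}
For \eqref{K1}, place $|\mathbf k|^{1/2}$ with each chain and take two Hilbert--Schmidt norms. For \eqref{K2}, take the operator norm on the shorter side and place $\mathbf k$ with the longer chain. For the trace norm, also split the longer chain into two halves.

\subsection{An application of Jensen's inequality}

\begin{lemma}\label{jensen}
$\ \tr(Z_\sigma T_\tau T_\tau^*)+\frac12\df(\tau)\le m(\tau)+O(\gamma^{1/2}\tau^n)$.
\end{lemma}

\begin{proof}
The operator $T_\tau$ maps $\E^\tau$ into $\E^\sigma$. Let $\hat T$ be its restriction to $\E^\tau$, extended by zero. By the definition of $Z_\sigma$ and $Z_\tau$, the operator $e^{Z_\sigma}\hat Te^{-Z_\tau}$ has the same Hilbert--Schmidt norm as $T'=e^{\sigma R}P_{t'}e^{-\tau R}$ on $\E$. Write $\hat T$ in eigenbases of $Z_\sigma$ and $Z_\tau$, and use $e^x\ge1+x$. This gives
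\begin{equation}\label{J}
2\tr(Z_\sigma\hat T\hat T^*)-2\tr(Z_\tau\hat T^*\hat T)\le\|T'\|_{\HS}^2-\|\hat T\|_{\HS}^2 .
\end{equation}
By \eqref{theta},
$\|T_\tau-\hat T\|_{\HS}\le\|(1-\Theta_\tau)T_\tau^*\|_{\HS}\lesssim\mu^{-2}\tau^{1+n/2}$.
So we may replace $\hat T$ by $T_\tau$ in \eqref{J}, at a cost $O(\tau^n/k^2)$. It remains to estimate the two norms on the right.

\emph{Upper bound for $T'$.} The family $U(s)=e^{(\tau-\Lambda s/t')R}P_se^{-\tau R}$ solves $U'=-\mathbf A(s)U$, with $U(0)=I$ and $U(t')=T'$. By Lemma \ref{R}(b), with $\e=C/k$,
\[
\operatorname{Re}\mathbf A(s)\ge Y:=(1-\e)H-(1+\e)\tau^2+\frac\Lambda{t'}R .
\]
Consider the induced equation on the $j$th exterior power. It shows that the product of the $j$ largest singular values of $T'$ is at most the product of the $j$ largest eigenvalues of $e^{-t'Y}$. Hence $\|T'\|^2_{\HS}\le\tr e^{-2t'Y}$ \cite[Ch.~II]{Bh}. The Golden--Thompson inequality now gives
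\[
\|T'\|_{\HS}^2\le e^{2b}\tr_\E(P_{2t'}e^{-2\Lambda R})+O(\tau^n/k)
\le e^{2b}\big(\tr(P_{2t'}w)-\df(\tau)\big)+O(\tau^n/k).
\]

\emph{Lower bound for $T_\tau$.} Let $\phi(s)=\tr(wS_s^*PS_s)$, where $P=P_{2(t'-s)}$. Then $\phi(0)=\tr(P_{2t'}w)$ and $\phi(t')=\|T_\tau\|_{\HS}^2$. With $e=|\nabla\rho|^2-1$, we have
\[
\phi'=2\sigma^2\phi+\tr\Big(wS_s^*\big(\sigma^2(eP+Pe)+\sigma[\D_\rho,P]\big)S_s\Big).
\]
Here $\|e\|_2\lesssim\gamma^{1/2}$. By Duhamel's formula and \eqref{cD}, $[\D_\rho,P]$ is an integral of terms $P_{s_1}\sigma^2\partial^*\mathbf k\,\partial P_{s_2}$ with $\|\mathbf k\|_2\lesssim h^{-1}$. By \eqref{K2}, the last trace therefore has $L^1(0,t')$ norm $O(\gamma^{1/2}\sigma^n)$. Since $t'\sigma^2=b+O(1/\sigma)$, we get
\[
\|T_\tau\|_{\HS}^2=e^{2b}\tr(P_{2t'}w)+O(\gamma^{1/2}\sigma^n).
\]
Insert both bounds into \eqref{J}.
\end{proof}

\subsection{The commutator}\label{sec:comm}

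Write $X\equiv X'$ if $\|X-X'\|_{\tr}\lesssim h\sigma^{n-1}$. By \eqref{cD}, $[A,A^*]=\sigma^3\partial^*\mathbf k\,\partial$, where
\begin{equation}\label{AA}
\mathbf k=-8\operatorname{diag}\big(\nabla^2\rho(\nabla\rho,\nabla\rho),\nabla^2\rho\big)+O(\sigma^{-1}h^{-2}).
\end{equation}

\begin{lemma}\label{order}
We have
\[
[S,S^*]\equiv t^2S[A,A^*]S^*,\qquad[S,w]S^*\equiv-tS[A,w]S^*,\qquad[S^*,w]S\equiv-tS[A^*,w]S^* .
\]
\end{lemma}

\begin{proof}
By Duhamel's formula,
\begin{equation}\label{duh}
[S,S^*]=\int_0^t\!\!\int_0^tS_sS^*_{s'}[A,A^*]S^*_{t-s'}S_{t-s}\,ds\,ds' .
\end{equation}
We must reorder the factors. Consider first the region where one of the four times is less than $h^4t$. By \eqref{K2} it contributes $O(\sigma^{n-1}h^2\|\mathbf k\|_2)$, which is $O(h\sigma^{n-1})$. The same holds for the reordered integrand.

On the remaining region, drop the error term in \eqref{AA}. Replace $\nabla^2\rho$ by the tensor of Lemma \ref{elem} with $\e=h^{2n+5}$. By \eqref{K1} this costs $O(h\sigma^{n-1})$, in either ordering.

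Let $Q$ denote bounds of the form $O(h^{-C})$. Now $\partial^*\mathbf k\,\partial$ is a sum of at most $Q$ products $\K=Y_1^*Y_2Y_3$. Here $Y_2$ is a function with $\|Y_2\|_\infty+\|\nabla Y_2\|_2\le Q$. Each of $Y_1,Y_3$ is either $1$ or $\sigma^{-1}X_a$ with $a$ being $Q$-regular.

Let $Y$ be one of the three factors of $\K$. Then $[Y,A]$ and $[Y,A^*]$ have the form $\sigma\partial^*\mathbf k'\partial$ with $\|\mathbf k'\|_2\le Q$. For a function this is immediate. For $X_a=\frac12(\D_a-\Delta a)$ it follows from \eqref{cD}, \eqref{boch} and
\[
[\D_a,\D_\rho]=4[\nabla a,\nabla\rho]\cdot\nabla+2X_a\Delta\rho-2X_\rho\Delta a .
\]
Call $S_s$ or $S_s^*$ \emph{long} if $s\ge ch^4t$. For long $V,V'$, Duhamel's formula and \eqref{K2} give
\[
\|[Y,V]\|_{\HS}+\|[V,V']\|_{\HS}\le Q\sigma^{n/2-1}.
\]
Suppose that $U$ and $U'$ are products of long factors. Then $UY_1^*$ and $Y_3U'$ have operator norm at most $Q$ and Hilbert--Schmidt norm at most $Q\sigma^{n/2}$. Hence $\|U[\K,V]U'\|_{\tr}\le Q\sigma^{n-1}$. So $\K$ can be moved to any interior position of the product.

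Likewise, two adjacent long factors can be exchanged at a cost $Q\sigma^{n-1}$, provided that $\K$ lies between two other long factors. This can be arranged by splitting factors. After boundedly many such moves, the product becomes $S\K S^*$. The prefactor in \eqref{duh} is $t^2\sigma^3=b^2/\sigma$, so the total cost is $Q\sigma^{n-2}$. This proves the first relation.

For the second, use $[S,w]S^*=-\int_0^tS_s[A,w]S_{t-s}S^*ds$, where
\[
\sigma^{-1}[A,w]=4\Lambda w\,\sigma^{-1}X_\rho-\sigma^{-1}\Delta w-4\Lambda w|\nabla\rho|^2 .
\]
This is already a sum of products of the above type, and the same argument applies. The third relation is proved in the same way.
\end{proof}

\begin{lemma}\label{hypo}
$\ \tr(Z_\sigma T_\tau T_\tau^*)\ge(1+2b\Lambda/\sigma)\,m(\sigma)-O(\gamma\sigma^n)$.
\end{lemma}

\begin{proof}
We have $SwS^*-S^*wS=w[S,S^*]+[S,w]S^*-[S^*,w]S$, and $[A-A^*,w]=-8\sigma\Lambda w|\nabla\rho|^2$. Since $w$ is Lipschitz, \eqref{chain} gives $\|[w,S]\partial^*\|\lesssim1/\sigma$. So $w$ can be moved past $S$ and absorbed into the coefficient \eqref{AA}. Lemma \ref{order} then yields
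\[
SwS^*-S^*wS\equiv\frac1\sigma S\Big(-8b^2\big(\sigma^{-2}\nabla^*w\,\nabla^2\rho\,\nabla+w\nabla^2\rho(\nabla\rho,\nabla\rho)\big)+8b\Lambda w|\nabla\rho|^2\Big)S^* .
\]
Next, $t-t'=2b\Lambda\sigma^{-3}+O(\sigma^{-4})$. By \eqref{gauss}, $\|\partial(S_s^*-S^*)\|_{\HS}\lesssim\sigma^{n/2-1}$ for $t'\le s\le t$. Therefore
\[
S_{t'}wS_{t'}^*-SwS^*=\int_{t'}^tS_s(Aw+wA^*)S_s^*\,ds\equiv\frac{4b\Lambda}\sigma S\big(\sigma^{-2}\nabla^*w\nabla-w|\nabla\rho|^2\big)S^* .
\]
Add the two relations and use \eqref{TT}. With $\mathcal B=\Lambda g-2b\nabla^2\rho$, we obtain
\begin{equation}\label{key}
T_\tau T_\tau^*-T_\sigma^*T_\sigma\equiv\frac{4b}\sigma\,S\Big(\sigma^{-2}\nabla^*w\mathcal B\,\nabla+w\,\mathcal B(\nabla\rho,\nabla\rho)\Big)S^* .
\end{equation}

The function $\kappa_1=(\kappa-\kappa_0)_+$ is supported in $B(z,r_0/4)$, and $\|\kappa_1\|_1\le C$. By \eqref{rho} and the choice of $\Lambda$,
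\[
\mathcal B\ge(\Lambda/2-2b\kappa_1-e)g,\qquad e\ge0,\quad\|e\|_1\lesssim\gamma .
\]
By \eqref{K1}, \eqref{rho} and the first relation of this proof, $Sw|\nabla\rho|^2S^*$ differs from $T_\sigma^*T_\sigma$ by $O(\gamma\sigma^n)$ in trace norm. Now pair \eqref{key} with $Z_\sigma$, which is nonnegative and $O(\sigma)$. This gives
\[
\tr(Z_\sigma T_\tau T_\tau^*)\ge\Big(1+\frac{2b\Lambda}\sigma\Big)m(\sigma)-\frac C\sigma\tr(Z_\sigma S\partial^*\kappa_1\partial S^*)-O(\gamma\sigma^n).
\]

The remaining trace equals $\int\kappa_1(y)\sum_f\langle Z_\sigma f,f\rangle\,dy$, where $f$ runs over the $n+1$ components of $\partial_yS(\cdot,y)$. By \eqref{gauss}, $\|f\|+\sigma^{-1}\|\nabla f\|\le C\sigma^{n/2}$. Up to an exponentially small error, we may cut $f$ off so that it is supported in $B(y,\gamma)$. Lemma \ref{R}(c) then gives
\[
\|e^{Z_\sigma}\Theta_\sigma f\|\le Ce^{7\gamma\sigma}\|f\| .
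\]
By Jensen's inequality for the spectral measure of $Z_\sigma$, we get $\langle Z_\sigma\Theta_\sigma f,\Theta_\sigma f\rangle\le C\gamma\sigma\|f\|^2$. With \eqref{theta}, it follows that $\langle Z_\sigma f,f\rangle\lesssim\gamma\sigma^{n+1}$. This proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop}}

Since $2b>n+2$, we have $1+2b\Lambda/\sigma\ge(\tau/\sigma)^{n+2}$. Lemmas \ref{jensen} and \ref{hypo} therefore give the monotonicity formula
\[
\frac{m(\tau-\Lambda)}{(\tau-\Lambda)^{n+2}}+\frac{\df(\tau)}{2\tau^{n+2}}\le\frac{m(\tau)}{\tau^{n+2}}+O\big(\gamma^{1/2}\tau^{-2}\big).
\]
Sum over $\tau=k+\Lambda,\,k+2\Lambda,\dots$ up to $k^2$. Use $0\le m(\tau)\lesssim\tau^{n+1}$ and $\df(\tau)\ge\df(k)$. We obtain
\[
k^{-n-1}\df(k)\lesssim k^{-2}+\gamma^{1/2}k^{-1}.
\]
This proves the proposition. \qed

\medskip
Let $\Pi^k$ be the projection onto the sum of those $E^1_q$ for which $I_q$ meets $[0,k^2]$. Extend $W$ by zero to $L^2(M_1)$.

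\begin{corollary}\label{cor}
For every $z\in B(p_1,r_0/4)$,
\[
\big\|\big(We^{-2\Lambda d_1}-e^{-2\Lambda d_2}W\big)\Pi^k\big\|_{\HS}^2\lesssim k^{n-c}.
\]
\end{corollary}

\begin{proof}
Let $Y_1=\Pi_1e^{-2\Lambda d_1}\Pi_1-e^{-2\Lambda R}$ and $Y_2=\Pi_2e^{-2\Lambda d_2}\Pi_2-We^{-2\Lambda R}W^*$. Then $0\le Y_i\le1$. Since $\Pi^k\le CP_{2b/k^2}$, Proposition \ref{prop} gives
\[
\|Y_1\Pi^k\|_{\HS}^2\le\tr(Y_1\Pi^k)\lesssim k^{n-c}.
\]
On $M_2$ it gives $\|Y_2W\Pi^k\|^2_{\HS}\lesssim k^{n-c}$. The operator in the statement equals
\[
(WY_1-Y_2W)\Pi^k-(1-\Pi_2)e^{-2\Lambda d_2}W\Pi^k .
\]
The last term has rank $O(k^n)$ and norm at most $CkL^{-1/2}$.
\end{proof}

\section{Transport along geodesics}

Corollary \ref{cor} matches the distances to points of the ball. To compare distances between two far points, we send a state from one to the other.

Let $V$ be a Hilbert--Schmidt operator on $L^2(M)$, and let $(e_j)$ be an orthonormal basis. We write $|V|^2(x)=\sum_j|Ve_j(x)|^2$, and use the same convention for other quadratic expressions in $V$. Put $\langle f\rangle_V=\int f|V|^2$ and $V_t=e^{-itH}V$. Let $\eta=k^{-c_2}$, where $c_2=c_2(n)$ is small, and let $\omega=k/(1+\eta)$.

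\begin{lemma}\label{beam}
For $x,y\in M$ there is an operator $V$, with range in the spectral subspace of $H$ for $[0,k^2]$, such that
\[
\|V\|_{\HS}=1,\qquad\|V\|^2\lesssim\eta^{-3n}k^{-n},\qquad\langle d(x,\cdot)^2\rangle_V+\langle d(y,\cdot)^2\rangle_{V_t}\lesssim\eta
\]
at the time $t=d(x,y)/2\omega$.
\end{lemma}

\begin{proof}
Write $d=d(y,\cdot)$ and $l=d(x)$. In this proof $h$ is a large power of $\eta$, and $c_2$ is so small that $k\ge h^{-C}$. Put $\rho=P_{h^2}d$ and $\varphi=P_{h^2}\cosh d$. We have $\nabla^2\cosh d\le(\cosh d)g$. Hence \eqref{approx} and Lemma \ref{smooth} give $|\varphi-\cosh d|\lesssim h$ and
\begin{equation}\label{phi}
\|\nabla\rho-\nabla d\|_1+\|\nabla\varphi-\sinh d\,\nabla d\|_1+\|(\nabla^2\varphi-\varphi g)_+\|_1\lesssim h^{c_1}.
\end{equation}

Let $V^0$ be the multiple of $p_{\eta^2}(x,\cdot)\,P_{(\eta^2k)^{-2}}$ that has Hilbert--Schmidt norm $1$. By the heat kernel bounds,
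\[
\|V^0\|^2\lesssim\eta^{-3n}k^{-n},\qquad|V^0|^2\lesssim\eta^{-n}e^{-d(x,\cdot)^2/C\eta^2},
\]
and also $\|\nabla V^0\|_{\HS}\lesssim\eta^2k$ and $\|HV^0\|_{\HS}\lesssim\eta^4k^2$. For $V^1=e^{-i\omega\rho}V^0$ we have
\[
(H-\omega^2)V^1=e^{-i\omega\rho}\big(H+i\omega\D_\rho+\omega^2(|\nabla\rho|^2-1)\big)V^0 .
\]
This is $O(\eta^2k^2)$ in Hilbert--Schmidt norm. Let $V=1_{[0,k^2]}(H)V^1$. As $k^2-\omega^2\ge c\eta k^2$, we get
\[
\|V-V^1\|_{\HS}+k^{-1}\|\nabla(V-V^1)\|_{\HS}\lesssim\eta .
\]
In particular $\langle d(x,\cdot)^2\rangle_V\lesssim\eta$.

Let $\phi(t)=\langle\varphi\rangle_{V_t}$. Then $\phi(0)=\cosh l+O(\eta)$. By \eqref{phi},
\[
\phi'(0)=2\operatorname{Im}\int\bar V\,\nabla\varphi\cdot\nabla V=-2\omega\big(\sinh l+O(\eta)\big).
\]
By \eqref{cD},
\[
\phi''=4\int\nabla^2\varphi(\nabla V_t,\nabla\bar V_t)+\int\nabla\Delta\varphi\cdot\nabla|V_t|^2 .
\]
Let $\phi_j$ be the orthonormal eigenfunctions, with eigenvalues $\lambda_j$. By \eqref{gauss}, we have the pointwise bound
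\[
|\nabla V_t|^2\le\|V\|^2\sum_{\lambda_j\le k^2}|\nabla\phi_j|^2\lesssim\eta^{-3n}k^2 .
\]
Therefore \eqref{phi} gives $\phi''\le4\int\varphi|\nabla V_t|^2+O(\eta k^2)$. Integrate by parts and use $\|(H-\omega^2)V_t\|_{\HS}\lesssim\eta^2k^2$. This gives
\[
\phi''\le4\omega^2\phi+O(\eta k^2).
\]
Consequently $\phi(l/2\omega)\le\cosh^2l-\sinh^2l+O(\eta)$. Thus $\langle\cosh d-1\rangle_{V_t}\lesssim\eta$ at $t=l/2\omega$. Finally, normalize $V$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{sharp}}

\subsection{Proof of Theorem \ref{main}}

Define maps $\mathbf f_i:M_i\to L^2(B(p_1,r_0/4))$ by
\[
\mathbf f_1(x)(z)=e^{-2\Lambda d(z,x)},\qquad\mathbf f_2(x')(z)=e^{-2\Lambda d(\Psi z,x')} .
\]
They are $C$-Lipschitz, and their values are $C$-Lipschitz functions of $z$. For such functions, the supremum over a slightly smaller ball is bounded by $C$ times the $L^2$ norm to the power $2/(n+2)$. Lemma \ref{coord} therefore gives
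\begin{equation}\label{inj}
d(x,y)\lesssim\|\mathbf f_i(x)-\mathbf f_i(y)\|^{1/(n+2)},\qquad x,y\in M_i .
\end{equation}
For $x\in M_1$, let $F(x)\in M_2$ minimize $\|\mathbf f_2(\cdot)-\mathbf f_1(x)\|$.

Let $x,y\in M_1$, and take $V$ and $t$ from Lemma \ref{beam}. Then $\Pi^kV=V$. Integrate Corollary \ref{cor} over $z$. If $c_2$ is small enough, we obtain
\[
\big\langle\|\mathbf f_2(\cdot)-\mathbf f_1(x)\|^2\big\rangle_{WV}\lesssim\big\langle\|\mathbf f_1(\cdot)-\mathbf f_1(x)\|^2\big\rangle_V+k^{n-c}\|V\|^2\lesssim\eta .
\]
Since $\|WV\|_{\HS}=1$, it follows that
\begin{equation}\label{F}
\|\mathbf f_2(F(x))-\mathbf f_1(x)\|\lesssim\eta^{1/2}.
\end{equation}
By \eqref{inj} and H\"older's inequality, $\langle d(F(x),\cdot)\rangle_{WV}\lesssim\eta^c$. In the same way, $\langle d(F(y),\cdot)\rangle_{WV_t}\lesssim\eta^c$.

We have $\|WV_t-e^{-itH_2}WV\|_{\HS}\le t\delta$. The range of $WV$ lies in the spectral subspace of $H_2$ for $[0,k^2+1]$. So along the Schr\"odinger flow on $M_2$, the expectation of a $1$-Lipschitz function changes at a rate at most $2\sqrt{k^2+1}$. Apply this to $d(F(x),\cdot)$:
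\[
d(F(x),F(y))\le\langle d(F(x),\cdot)\rangle_{WV_t}+O(\eta^c)\le2t\sqrt{k^2+1}+O(\eta^c)=d(x,y)+O(\eta^c).
\]

Exchanging the manifolds gives a map $F':M_2\to M_1$ with the same properties. By \eqref{F} and \eqref{inj}, the maps $F'F$ and $FF'$ move points by $O(\eta^c)$. Hence $F$ distorts distances by $O(\eta^c)$, and its image is $O(\eta^c)$-dense. Finally $\|\mathbf f_2(p_2)-\mathbf f_1(p_1)\|\le C\delta$, so $d(F(p_1),p_2)\lesssim\eta^c$. Thus $d_{GH}\lesssim k^{-c}$, which is \eqref{est}. \qed

\subsection{Proof of Theorem \ref{sharp}}

It suffices to treat $n=3$, and then to multiply by a fixed flat torus. Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with eigenvalues $e^{\pm\alpha}$, where $0<\alpha<1$. On $(\R^2/\mathbb Z^2)\times\R$ consider the metric
\[
dx^2+|A^xdy|^2 ,
\]
which has $|\operatorname{Sec}|\le\alpha^2$. Let $m=\lfloor D\rfloor$, and let $M_\pm$ be the quotient by the isometry $(y,x)\mapsto(\pm A^{-m}y,x+m)$. Take the base point $(0,0)$, and let $\Psi$ be the identity map.

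The diameters of $M_\pm$ are at most $m/2+C$, and their injectivity radii are bounded below independently of $m$. The torsion subgroups of $H_1(M_\pm;\mathbb Z)$ have the different orders $|2\mp\tr A^m|$. So $M_+$ and $M_-$ are not homotopy equivalent. Both are uniformly locally contractible, and therefore $d_{GH}(M_+,M_-)\ge c$ by \cite{Pe}.

For $0\ne\xi\in2\pi\mathbb Z^2$, the Laplacian acts on functions $f(x)e^{i\xi\cdot y}$ as $-\partial_x^2+V_\xi$, where
\[
V_\xi(x)=|A^{-x}\xi|^2=2N_\xi\cosh\big(2\alpha(x-x_\xi)\big),\qquad N_\xi=\frac{|\xi_1^2-\xi_1\xi_2-\xi_2^2|}{\sqrt5}\ge1 .
\]
We have $x_{A\xi}=x_\xi+1$ and $x_{-\xi}=x_\xi$. So the set $\Xi=\{\xi:-m/2\le x_\xi<m/2\}$ meets every nonzero orbit of $A^m$ exactly once, and the same is true for $-A^m$. For $\xi\in\Xi$ and a normalized eigenfunction $f$ of $-\partial_x^2+V_\xi$ on $\R$, put
\[
\phi^\pm=\sum_{j\in\mathbb Z}f(x-jm)\,e^{i(\pm1)^jA^{jm}\xi\cdot y}.
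\]
Together with the eigenfunctions that depend on $x$ alone, these form orthonormal eigenbases of $M_\pm$. Define $W$ by $W\phi^+=\phi^-$, and as the identity on functions of $x$. Then $W$ is unitary and intertwines the Laplacians exactly.

Let $L=e^{\alpha m/8}$, and suppose that the eigenvalue of $f$ is at most $L+1$. For $|x-x_\xi|\ge m/4$ we have $V_\xi\ge e^{\alpha m/2}$. Comparison with exponentials gives, for large $m$,
\[
\|f\|_{L^2(|x-x_\xi|\ge m/2-1)}\le C\exp(-ce^{\alpha m/4})\le\tfrac12e^{-L}.
\]
The terms with $j=0$ in $\phi^+$ and $\phi^-$ coincide. On the slab $|x|<1$, all other terms involve only this tail of $f$. Different pairs $(\xi,j)$ give orthogonal Fourier modes, and each $\xi$ contributes at most one function to a given eigenspace. Hence $\|W\phi-\phi\|_{L^2(|x|<1)}\le e^{-L}\|\phi\|$ on each eigenspace with eigenvalue at most $L+1$. The data are therefore $(L,e^{-L})$-close. \qed

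\end{document}
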